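\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\dr}{\partial}
\newcommand{\II}{I\!I}
\newcommand{\eps}{\epsilon}
\newcommand{\cL}{{\cal L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\dv}{div}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{ex}{Example}

\begin{document}

\title{The Schl\"afli formula and the H\"older exponent $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\begin{center}{\bf Abstract}\end{center}

Rivin and Schlenker proved a Schl\"afli formula for smooth hypersurfaces
moving in an Einstein manifold. We show that it holds for $C^{1,\alpha}$
hypersurfaces for every $\alpha>1/3$, provided the induced metric is
$C^\beta$ with $\alpha+\beta>1$. We also show that it fails for every
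$\alpha<1/3$, even when the induced metric is smooth and fixed. In
particular, the round sphere can be turned inside out along a
continuously differentiable path of $C^{1,\alpha}$ isometric immersions
if $\alpha<1/3$, and cannot if $\alpha>1/3$.

\begin{center}{\bf R\'esum\'e}\end{center}

Nous \'etendons la formule de Schl\"afli de Rivin et Schlenker aux
hypersurfaces de classe $C^{1,\alpha}$, $\alpha>1/3$, dont la m\'etrique
induite est de classe $C^\beta$ avec $\alpha+\beta>1$. Un retournement
isom\'etrique de la sph\`ere montre que l'exposant $1/3$ est optimal.
\end{quote}

\bigskip

When a polyhedron moves in an $(m+1)$-dimensional space of constant
curvature $K$, its volume $V$, its dihedral angles $\theta_i$ and the
volumes $W_i$ of its codimension 2 faces satisfy Schl\"afli's relation
$mKV'=\sum W_i\theta_i'$. Rivin and Schlenker \cite{RS99,RS00} found its
counterpart for a smooth closed hypersurface $\Sigma$ moving in an
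Einstein manifold of scalar curvature $S$. It involves the induced metric
$I$, the second fundamental form $\II$ and the mean curvature $H$.

\medskip
{\bf The smooth Schl\"afli formula:}
\begin{equation}\label{schlafli}
\frac{S}{m+1}V'=\int_\Sigma\Big(H'+\frac12\langle I',\II\rangle\Big)dA~.
\end{equation}
They also allowed the Einstein metric to vary. In Euclidean space,
(\ref{schlafli}) implies the theorem of Almgren and Rivin \cite{AR98}
that $\int H\,dA$ is unchanged by a {\em bending}, that is, by a
deformation which fixes $I$. Our purpose is to determine how much
H\"older regularity the formula requires.

Souam \cite{Sou04} extended (\ref{schlafli}) to piecewise smooth
hypersurfaces. Related formulas hold for convex cores \cite{Bon98},
subanalytic sets \cite{Ber03} and Epstein surfaces which are not immersed
\cite{BBVW}. In those settings the curvature is at worst a measure. For a
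$C^{1,\alpha}$ immersion $f$ with normal $n$, the expression
$\II=-\langle df,dn\rangle$ is the product of a $C^\alpha$ function with
the derivative of another one. Such a product is defined for
$\alpha>1/2$, and this is the basis of the weak second fundamental forms
of \cite{DP20,LPS21}.

Section 1 goes below that exponent. We show that $\II$ has a canonical
meaning, and that (\ref{schlafli}) holds, for all $\alpha>1/3$, if $I$ is
$C^\beta$ with $\alpha+\beta>1$ (Theorem \ref{main}). The condition on
$I$ is automatic for $\alpha>1/2$, and it holds for bendings of a smooth
metric. Dihedral angles can be allowed as well (Theorem \ref{piecewise}).
The proof uses the commutator estimate of Constantin, E and Titi
\cite{CET94}, which Conti, De Lellis and Sz\'ekelyhidi \cite{CDS12}
brought to isometric immersions. The additional step is to treat the
mollification scale as a deformation parameter and to control the
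tangential motion by Korn's inequality. Section 2 lets the ambient metric
vary.

Sections 3 and 4 show that $1/3$ cannot be lowered. For $\alpha<1/3$, any
two regularly homotopic smooth isometric immersions of a closed surface
in $\R^3$ are joined by a $C^{1,\alpha}$ bending, with any prescribed
finite number of derivatives in time (Theorem \ref{flexible}). Thus the
total mean curvature behaves like the energy in Onsager's conjecture for
the Euler equations.

Flexibility in the class $C^1$ is due to Nash and Kuiper
\cite{Nas54,Kui55}; see \cite{Gro86} for the associated $h$-principle.
For a single immersion of a disc, Cao, Hirsch and Inauen \cite{CHI25}
reached all exponents below $1/3$; see \cite{IL26} for the present state
of this subject. Cao and Sz\'ekelyhidi \cite{CS19} treated closed
surfaces below $1/5$, and it is remarked in \cite{CHI25} that the two
methods can be combined. We use ideas from both. What we must add is a
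dependence on a parameter which is differentiable in the $C^{1,\alpha}$
norm, with prescribed smooth ends. On the other side, rigidity of the
round sphere is known for $\alpha>2/3$ by work of Borisov; see
\cite{CDS12,NN26}.

We use the conventions of \cite{RS00}. The Einstein manifold $(M,g)$ is
smooth and oriented, of dimension $m+1\geq3$, with connection $D$ and
curvature $R(X,Y)=[D_X,D_Y]-D_{[X,Y]}$. The $m$-manifold $\Sigma$ is
smooth, closed and oriented. An immersion $f:\Sigma\to M$ has oriented
unit normal $n$ and shape operator $B=-Dn$, and $\II=I(B\cdot,\cdot)$,
$H=\tr B$. A prime is a derivative in $t\in[0,1]$, covariant where
appropriate, and $V'=\int_\Sigma\langle f',n\rangle dA$. The symbol $\dr$
denotes derivatives in local coordinates on $\Sigma$. H\"older norms of
maps to $M$ refer to a fixed smooth embedding of $M$ in some $\R^N$.

\section{Deformation of $C^{1,\alpha}$ hypersurfaces}

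Fix exponents
$$ \frac13<\alpha<1~,\qquad 1-\alpha<\beta<1~. $$
An immersion $f$ is {\em of class} $(\alpha,\beta)$ if $f$ is
$C^{1,\alpha}$ and $I$ is $C^\beta$. A family of immersions $(f_t)$ is a
{\em deformation of class} $(\alpha,\beta)$ if $t\mapsto(f_t,I_t)$ is a
$C^1$ path in $C^{1,\alpha}\times C^\beta$. For $\alpha>1/2$, every $C^1$
path of $C^{1,\alpha}$ immersions is of class $(\alpha,\alpha)$. For any
$\alpha$, a torus of revolution whose profile is a $C^{1,\alpha}$ curve
parametrized by arc length is of class $(\alpha,\beta)$.

Lowering $\beta$ enlarges these classes. Since $1-\alpha<2\alpha$, we may
and do assume that $\beta\leq2\alpha$. This is where $\alpha>1/3$ is used.

\begin{thm}\label{main}
\begin{enumerate}
\item Let $f:\Sigma\to M$ be of class $(\alpha,\beta)$. There are smooth
immersions $f_j$ converging to $f$ in $C^1$ with $(f_j,I_j)$ bounded in
$C^{1,\alpha}\times C^\beta$. For each $C^\beta$ symmetric 2-tensor
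$\Phi$, the limit
$$ \int_\Sigma\langle\Phi,\II\rangle dA:=
\lim_{j\to\infty}\int_\Sigma\langle\Phi,\II_j\rangle dA $$
exists and is the same for all such sequences. It is a bounded linear
function of $\Phi$, and has its usual value if $f$ is $C^2$.
\item Along a deformation of class $(\alpha,\beta)$, the total mean
curvature $\int_\Sigma H\,dA$ is a $C^1$ function of $t$, and
(\ref{schlafli}) holds.
\end{enumerate}
\end{thm}

In the limit above, the scalar product and $dA$ are those of $I$. For a
$C^\beta$ function $\phi$ we set
$\int\phi H\,dA=\int\langle\phi I,\II\rangle dA$, and the term containing
$H'$ is read through the product rule:
$$ \int H'dA=\Big(\int H\,dA\Big)'-\frac12\int\langle I',I\rangle H\,dA~. $$

We begin with the smooth computation. Consider a family of smooth
immersions with velocity $v$, and put
$$ \eta_j=\langle D_jv,n\rangle~,\qquad A_{ij}=\langle D_iv,\dr_jf\rangle~. $$
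Then $I'_{ij}=A_{ij}+A_{ji}$ and $n'=-I^{jl}\eta_j\dr_lf$.
Differentiating $\II_{ij}=\langle D_i\dr_jf,n\rangle$ gives
\begin{equation}\label{varII}
\II'_{ij}=\dr_i\eta_j-\Gamma_{ij}^l\eta_l+B_i^lA_{jl}
+\langle R(v,\dr_if)\dr_jf,n\rangle~,
\end{equation}
where $\Gamma$ denotes the Christoffel symbols of $I$. As
$H'=\tr(\II')-\langle I',\II\rangle$, the trace of (\ref{varII}) is
$$ H'+\frac12\langle I',\II\rangle=\dv\eta+\ric(v,n)~. $$
Let $\Omega$ be either $\Sigma$ or an $m$-simplex of a smooth
triangulation, with exterior unit conormal $\nu$. Integration yields
\begin{equation}\label{local}
\Big(\int_\Omega H\,dA\Big)'=\frac{S}{m+1}\int_\Omega\langle f',n\rangle dA
+\frac12\int_\Omega\langle I',HI-\II\rangle dA
-\int_{\dr\Omega}\langle n',\nu\rangle~.
\end{equation}
We shall extend (\ref{local}) to deformations of class $(\alpha,\beta)$
defined near $\Omega$.

Take a finite partition of unity $(\vartheta_a)$ subordinate to charts,
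and an even, compactly supported mollifier $\varphi_\eps$. Write $*_a$
for convolution in the chart $a$, and $\pi$ for a smooth retraction onto
$M$ of a neighborhood of $M$ in $\R^N$. Set
$$ J_\eps F=\sum_a\vartheta_a\,(\varphi_\eps*_aF)~,\qquad
f_\eps=\pi\circ J_\eps f~. $$
An index $\eps$ marks the quantities attached to $f_\eps$.

\begin{lemma}\label{smoothing}
Let $f$ be of class $(\alpha,\beta)$ and let $v=\dr_\eps f_\eps$. For
small $\eps$, the map $f_\eps$ is an immersion near $\Omega$, and
$$ |df_\eps-df|+|v|\leq C\eps^\alpha~,\quad
|\dr^2f_\eps|+|\dr v|\leq C\eps^{\alpha-1}~,\quad
|\dr^2v|\leq C\eps^{\alpha-2}~, $$
$$ |I_\eps-I|\leq C\eps^\beta~,\qquad
|\dr I_\eps|+|\dr_\eps I_\eps|\leq C\eps^{\beta-1}~. $$
These statements are uniform when $(f,I)$ is bounded in
$C^{1,\alpha}\times C^\beta$, $I$ has a positive lower bound, and the
image stays in a compact set. For a deformation of class $(\alpha,\beta)$
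we also have $|df'_\eps-df'|\leq C\eps^\alpha$ and
$|I'_\eps-I'|\leq C\eps^\beta$.
\end{lemma}

{\bf Proof:} An even kernel reproduces affine functions. Subtracting from
$f$ its first order Taylor polynomial in each chart therefore gives
$|v|\leq C\eps^\alpha$.

Fix $\eps_0$, a point $x_0$ and a chart around it. Write $F=O^*(s)$ if
the derivatives of $F$ in $(x,\eps)$ of order $j=0,1,2$ at $(x_0,\eps_0)$
are bounded by $Cs\eps_0^{-j}$. There is a ball $U$ of radius $C\eps_0$
about $x_0$ such that $|F|\leq s$ on $U$ implies
$\varphi_\eps*_aF=O^*(s)$. As $J_\eps$ preserves constants,
$$ J_\eps f=f(x_0)+O^*(\eps_0)~,\qquad
\dr_iJ_\eps f=J_\eps\dr_if+O^*(\eps_0)~. $$
For the second relation, note that $f$ can be replaced by $f-f(x_0)$ in
$\sum_a\dr_i\vartheta_a\,(\varphi_\eps*_af)$. Moreover, if
$\dr_i=c^l\dr^a_l$ in the chart $a$, then $c^l$ can be replaced by
$c^l-c^l(x_0)$ in the commutator of $\dr_i$ with $\varphi_\eps*_a$.

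Write $df=Z_0+Z$, with $Z_0=df(x_0)$ and $|Z|\leq C\eps_0^\alpha$ on $U$.
Then $df_\eps=Z_0+O^*(\eps_0^\alpha)$, which proves the first line of
estimates. Let $g_0$ be the value of $\pi^*g$ at $f(x_0)$, and put
$\ell(Z)=g_0(Z_0,Z)+g_0(Z,Z_0)$. Since $I=f^*\pi^*g$ and
$I_\eps=(J_\eps f)^*\pi^*g$,
\begin{align*}
I&=I(x_0)+\ell(Z)+O(\eps_0^{2\alpha}+\eps_0)\quad\mbox{on }U~,\\
I_\eps&=I(x_0)+J_\eps\ell(Z)+O^*(\eps_0^{2\alpha}+\eps_0)~.
\end{align*}
The first equation gives $|\ell(Z)|\leq C\eps_0^\beta$ on $U$. The second
then gives $I_\eps=I(x_0)+O^*(\eps_0^\beta)$, which is the second line.

For a deformation, $f-f(x_0)$, $Z$ and $I-I(x_0)$ obey the same bounds on
$U$ after one differentiation in $t$. The argument therefore applies with
$|F|+|F'|$ in place of $|F|$. $\Box$

\medskip

Although $\II_\eps$ may be as large as $\eps^{\alpha-1}$, it converges
weakly, by the next estimate.

\begin{lemma}\label{scale}
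If the functions $\Phi^{ij}$ are $C^\beta$ and supported in a fixed
compact part of a chart, then, with the same uniformity,
$$ \left|\frac{d}{d\eps}\int_\Omega\Phi^{ij}\,\II_{\eps,ij}\,dx\right|
\leq C\eps^{\alpha+\beta-2}\|\Phi\|_{C^\beta}~. $$
\end{lemma}

{\bf Proof:} Normalize $\|\Phi\|_{C^\beta}=1$, and apply (\ref{varII})
with $\eps$ as the parameter. By Lemma \ref{smoothing},
$$ |\eta|+|B|\leq C\eps^{\alpha-1}~,\qquad|\dr\eta|\leq C\eps^{\alpha-2}~,
\qquad|\Gamma|\leq C\eps^{\beta-1}~. $$
This takes care of the second and fourth terms of (\ref{varII}).

For the first term, put $\Phi_\eps=\varphi_\eps*\Phi$. The contribution
of $\Phi-\Phi_\eps$ is $O(\eps^\beta\eps^{\alpha-2})$. After an
integration by parts, that of $\Phi_\eps$ is
$O(\eps^{\beta-1}\eps^{\alpha-1})$, plus a boundary term which is
$O(\eps^{\alpha-1})$.

For the third term it suffices to show that
$\|A\|_{L^2}\leq C\eps^{\beta-1}$ on the support of $\Phi$ in $\Omega$.
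Put $\xi_j=\langle v,\dr_jf_\eps\rangle$. Then $|\xi|\leq C\eps^\alpha$
and
$$ \dr_i\xi_j=A_{ij}+\langle v,D_i\dr_jf_\eps\rangle
=A_{ij}+O(\eps^{2\alpha-1})~. $$
Since $A_{ij}+A_{ji}=\dr_\eps I_{\eps,ij}$ and $\beta\leq2\alpha$, the
symmetric part of $\dr\xi$ is $O(\eps^{\beta-1})$. A compactly supported
1-form $\omega$ on $\R^m$ satisfies Korn's identity
$$ \int\sum_{i,j}(\dr_i\omega_j+\dr_j\omega_i)^2
=2\int|\dr\omega|^2+2\int\Big(\sum_i\dr_i\omega_i\Big)^2~. $$
Apply it to the product of $\xi$ with a fixed cut-off function. This
bounds $\dr\xi$, and hence $A$, by $C\eps^{\beta-1}$ in $L^2$. $\Box$

\medskip

{\bf Proof of Theorem \ref{main}:} The bound of Lemma \ref{scale} is
integrable at $\eps=0$. Using a partition of unity, we can thus define
$\int_\Omega\langle\Phi,\II\rangle dA$ as the limit of
$\int_\Omega\langle\Phi,\II_\eps\rangle dA$, and
\begin{equation}\label{rate}
\left|\int_\Omega\langle\Phi,\II-\II_\eps\rangle dA\right|
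\leq C\eps^{\alpha+\beta-1}\|\Phi\|_{C^\beta}~.
\end{equation}
If $f$ is $C^2$, then $f_\eps\to f$ in $C^2$, so this is the usual
integral.

The pairs $(f_\eps,I_\eps)$ are bounded in $C^{1,\alpha}\times C^\beta$:
use the derivative bounds of Lemma \ref{smoothing} at distances below
$\eps$, and the comparison with $(df,I)$ at larger distances. So
sequences as in the statement exist. Let $(f_j)$ be any of them. By
Lemma \ref{scale}, replacing $\II_j$ by $\II_{j,\eps}$ changes
$\int\langle\Phi,\II_j\rangle dA$ by $O(\eps^{\alpha+\beta-1})$,
uniformly in $j$. For fixed $\eps$, $f_{j,\eps}\to f_\eps$ in $C^2$.
Together with (\ref{rate}), this proves the first assertion.

Now let $(f_t)$ be a deformation of class $(\alpha,\beta)$, and write
(\ref{local}) for $t\mapsto f_{t,\eps}$. The first and last integrals on
the right involve only $f,df,f',df'$, so they converge uniformly in $t$
as $\eps\to0$. The middle integrand is linear in $\II_\eps$, with
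coefficients which are smooth functions of $(I_\eps,I'_\eps)$. Replacing
this pair by $(I,I')$ costs $O(\eps^\beta\eps^{\alpha-1})$. The
coefficients are then bounded in $C^\beta$, and (\ref{rate}) gives
uniform convergence again.

Thus the $C^1$ functions $\int_\Omega H_\eps dA_\eps$ converge uniformly
together with their derivatives. Their limit is $C^1$ and satisfies
(\ref{local}). For $\Omega=\Sigma$ this is (\ref{schlafli}). $\Box$

\medskip

Korn's identity was used only in coordinates, so positivity of $g$ played
no part in this proof. Theorem \ref{main} therefore also holds for
space-like hypersurfaces of Lorentzian Einstein manifolds. There
$\int\langle f',n\rangle dA$ is minus the variation of the volume.

Keeping the boundary term gives a statement which contains both the
polyhedral formula and the piecewise smooth one in the Riemannian case.

\begin{thm}\label{piecewise}
Let $\Sigma$ be smoothly triangulated, and let $f_t:\Sigma\to M$ be
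continuous maps whose restriction to each $m$-simplex extends to a
deformation of class $(\alpha,\beta)$ of a neighborhood of that simplex.
Let $\theta_i$ be the dihedral angle along the $(m-1)$-simplex $F_i$,
measured on the side opposite to $n$. Then
$$ \frac{S}{m+1}V'=\sum_\Omega\int_\Omega
\Big(H'+\frac12\langle I',\II\rangle\Big)dA+\sum_i\int_{F_i}\theta_i'~, $$
where $\Omega$ runs over the $m$-simplices.
\end{thm}

{\bf Proof:} Add the identities (\ref{local}). Along $F_i$, the normals
and conormals of the two adjacent simplices are related by
$$ n_2=-\cos\theta_i\,n_1+\sin\theta_i\,\nu_1~,\qquad
\nu_2=\sin\theta_i\,n_1+\cos\theta_i\,\nu_1~. $$
Differentiating the first relation gives
$\langle n_1',\nu_1\rangle+\langle n_2',\nu_2\rangle=\theta_i'$. $\Box$

\begin{cor}\label{bending}
Let $\alpha>1/3$, and let $(f_t)$ be a $C^1$ path in
$C^{1,\alpha}(\Sigma,M)$ of isometric immersions of a fixed smooth
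metric. Then $(\int H\,dA)'=\frac{S}{m+1}V'$. In a Ricci-flat manifold,
the total mean curvature is constant.
\end{cor}

\section{Einstein manifolds with $C^{1,\alpha}$ boundary}

The second form of the smooth formula, \cite[Theorem 8]{RS00}, extends to
the same range of exponents.

\begin{thm}\label{einstein}
Let $(g_t)$ be a smooth family of Einstein metrics on $M$ with the same
scalar curvature $S$. Let $(f_t)$ be embeddings of $\Sigma$ which bound a
continuous family of compact domains, with exterior normal $n$ and
$g_t$-volume $V_t$. If $t\mapsto(f_t,f_t^*g_t)$ is a $C^1$ path in
$C^{1,\alpha}\times C^\beta$, then (\ref{schlafli}) holds with
$V'=dV_t/dt$.
\end{thm}

{\bf Proof:} For smooth embeddings, the variations of $f$ and of $g$ can
be treated separately, and the first is covered by (\ref{local}). We
recall the argument for the second. With $h=g'$ and $Y=\dv h-d\tr h$, the
standard variation formulas for the scalar and mean curvatures read
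$$ 0=S'=\dv Y-\frac{S}{m+1}\tr h~,\qquad
2H'+\langle h,\II\rangle=Y(n)+\dv_\Sigma\big(h(n,\cdot)|_{T\Sigma}\big)~. $$
Integrate the first over the domain and the second over $\Sigma$. Since
$2V'=\int\tr h$, the result is (\ref{schlafli}).

In general, the maps $f_{t,\eps}$ are smooth embeddings for small $\eps$,
and bound domains whose volumes $V_{t,\eps}$ tend to $V_t$. The
derivative of $V_{t,\eps}$ is the sum of
$\int_\Sigma\langle f'_\eps,n_\eps\rangle dA_\eps$ and of half the
integral of $\tr h$ over the domain, so it converges uniformly. The proof
of Lemma \ref{smoothing} is unchanged when $\pi^*g$ depends smoothly on
$t$, and Lemma \ref{scale} is uniform in $t$. We can therefore pass to
the limit exactly as for Theorem \ref{main}. $\Box$

\section{Corrugations with a parameter}

This section contains the local construction needed for $\alpha<1/3$. We
fix an integer $k\geq1$, and consider functions of
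$(t,x)\in[0,1]\times\R^2$. The symbols $d$ and $\dr$ act on $x$ only. If
$u$ takes values in $\R^3$, then $u^*e$ is the metric induced by
$u(t,\cdot)$.

Put $\phi_1=x_1$, $\phi_2=2x_1+x_2$ and $\phi_3=x_2$. Each symmetric
2-tensor can be written uniquely as $E=\sum E_i\,d\phi_i^2$. Let
$$ G_0=d\phi_1^2+d\phi_2^2+10\,d\phi_3^2~, $$
and fix $\sigma>0$ such that $|E|\leq2\sigma$ implies $|E_i|\leq1/4$ for
all $i$. It then also implies $-G_0/4\leq E\leq G_0/4$.

\begin{prop}\label{chart}
Let $0<\alpha_1<\alpha_0<1/3$, and let $p\geq2$ be an integer with
$\alpha_0(1-2k/p)>\alpha_1$. There is $\delta_0>0$, depending only on
$\alpha_0$ and $k$, with the following property. Let $U$ be a closed
disc, and suppose that, on $[0,1]\times U$:
\begin{itemize}
\item $u$ is a $C^k$ path in $C^{1,\alpha_0}(U,\R^3)$, the metric
$\gamma=u^*e$ is smooth in $(t,x)$, and $G_0/2\leq\gamma\leq2G_0$;
\item $G$ is a smooth symmetric 2-tensor with $|G-G_0|\leq\sigma$;
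\item $\rho=\psi^p\leq\delta_0$, where $\psi\geq0$ is smooth and vanishes
near $[0,1]\times\dr U$.
\end{itemize}
Then there is a $C^k$ path $\tilde u$ in $C^{1,\alpha_1}(U,\R^3)$ such
that $\tilde u^*e=\gamma+\rho G$, and $\tilde u=u$ wherever $\rho=0$. It
satisfies $|d\tilde u(X)-du(X)|\leq\frac12|du(X)|$ for all vectors $X$,
and can be chosen arbitrarily close to $u$ in $C^0$.
\end{prop}

Time derivatives will be recorded by the pointwise quantity
$$ |F|_\tau=\sum_{i=0}^k\frac{|\dr_t^iF|}{i!\,\tau^i}~,\qquad\tau\geq1~. $$
It is submultiplicative and non-increasing in $\tau$. We write
$F=O(s;\mu)$ if $|\dr^jF|_\tau\leq Cs\mu^j$ for the finitely many
$j\geq0$ that are needed. Here $s$ may depend on the point; it is only a
bound, and is never differentiated. Such estimates can be multiplied. By
the chain rule, if $F=O(r^2;\mu)$ and $F\geq r^2/2$, then
$F^{\pm1/2}=O(r^{\pm1};\mu)$.

The next lemma is a pointwise version, with a parameter, of the stage of
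\cite{CHI25}. The repeated integration by parts comes from that paper,
and the iteration for the amplitudes goes back to K\"all\'en
\cite{Kal78}. See also \cite{IL26} for the expansion (\ref{expand}). We
apply the first two corrugations together, at one frequency. All phases
are independent of $t$, so that time derivatives cost no power of the
frequency.

\begin{lemma}\label{stage}
Given an integer $P\geq3$ and $C_0>0$, there are $C$ and $L_0$, depending
only on $P,C_0,k$, for which the following holds. Let $L\geq L_0$ and
$\mu,\tau\geq1$. On a relatively open set $W\subset[0,1]\times\R^2$, let
$r$ be a function with $0<r\leq L^{-P}$. Let a map $u$ and a symmetric
2-tensor $\Delta$ have continuous derivatives $\dr_t^i\dr^j$ for
$i\leq k$ and all $j$. Suppose that
$$ G_0/3\leq u^*e\leq3G_0~,\qquad|du|_\tau\leq C_0~,\qquad
|\Delta-r^2G_0|\leq2\sigma r^2~, $$
$$ |\dr^{j+2}u|_\tau\leq C_0r\mu^{j+1}~,\qquad
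|\dr^j\Delta|_\tau\leq C_0r^2\mu^j\qquad(0\leq j\leq2P+5)~. $$
Then there is a map $v$ on $W$, with the same regularity, such that
$$ |v^*e-u^*e-\Delta|_\tau\leq Cr^2L^{-P}~, $$
$$ \mu|v-u|_\tau+|dv-du|_\tau\leq Cr~,\qquad
|\dr^2v|_\tau\leq Cr\mu L^{P+1}~. $$
\end{lemma}

{\bf Proof:} For a 1-form $\xi$, put
$(\cL\xi)_{ij}=\dr_i\xi_j+\dr_j\xi_i$, and let $\xi^\sharp$ be its dual
vector for $u^*e$. Suppose that $\lambda\geq\mu$,
$w=O(r/\lambda;\lambda)$ and $\xi=O(r^2/\lambda;\lambda)$, and set
$$ Y=wn+du(\xi^\sharp)=O(r/\lambda;\lambda)~. $$
Since $\dr n=O(r\mu;\mu)$, we have $\dr_iY=(\dr_iw)n+O(r^2;\lambda)$. Also
$$ \langle\dr_iu,\dr_jY\rangle=\dr_j\xi_i-\langle\dr_i\dr_ju,Y\rangle
=\dr_j\xi_i-w\II_{ij}+O(r^3;\lambda)~. $$
Consequently
\begin{equation}\label{expand}
(u+Y)^*e=u^*e+\cL\xi+dw^2-2w\II+O(r^3;\lambda)~.
\end{equation}
The last term is acceptable, because $r\leq L^{-P}$. We shall make two
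perturbations of this kind.

For the first one, take $\lambda=L\mu$. For $a=(a_1,a_2)$, let
$Q(a)=\lambda^{-2}(da_1^2+da_2^2)$. Define
$$ a^{(0)}=0~,\qquad a_i^{(s+1)}=\big(\Delta_i-Q_i(a^{(s)})\big)^{1/2}
\qquad(i=1,2,\ \ 0\leq s\leq P)~. $$
Inductively, $Q(a^{(s)})=O(r^2L^{-2};\mu)$, the radicands lie in
$[r^2/2,2r^2]$ if $L_0$ is large, and $a^{(s+1)}=O(r;\mu)$. The identity
$$ a_i^{(s+1)}-a_i^{(s)}=
\frac{Q_i(a^{(s-1)})-Q_i(a^{(s)})}{a_i^{(s+1)}+a_i^{(s)}}\qquad(s\geq1) $$
then gives $a^{(s+1)}-a^{(s)}=O(rL^{-2s};\mu)$. So $a=a^{(P+1)}$ satisfies
\begin{equation}\label{amplitude}
a_i^2+Q_i(a)=\Delta_i+O(r^2L^{-P};\mu)\qquad(i=1,2)~.
\end{equation}

Set $w=\sqrt2\,\lambda^{-1}(a_1\sin\lambda\phi_1+a_2\sin\lambda\phi_2)$.
Expanding the products of sines and cosines gives
$$ dw^2-2w\II=a_1^2d\phi_1^2+a_2^2d\phi_2^2+Q(a)
+{\rm Re}\sum_\phi e^{i\lambda\phi}E^\phi~, $$
where $\phi$ runs over
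$\phi_1,\phi_2,2\phi_1,2\phi_2,\phi_2+\phi_1,\phi_2-\phi_1$, and
$E^\phi=O(r^2;\mu)$. Up to errors $O(r^2/L;\mu)$, the coefficients are
$$ E^{\phi_i}=0~,\qquad E^{2\phi_i}=a_i^2d\phi_i^2~,\qquad
E^{\phi_2\pm\phi_1}=a_1a_2(d\phi_1\otimes d\phi_2+d\phi_2\otimes d\phi_1)~. $$

Each of the six phases has $\dr_1\phi\neq0$. So there is a constant
vector $X$ with $d\phi(X)=0$ and $d\phi_3(X)=1$, and any symmetric $E$
can be written as
$$ E=E(X,X)\,d\phi_3^2+\omega\otimes d\phi+d\phi\otimes\omega~, $$
with $\omega$ a linear function of $E$. It follows that
$$ e^{i\lambda\phi}E+\cL\Big(\frac i\lambda e^{i\lambda\phi}\omega\Big)
=e^{i\lambda\phi}E(X,X)\,d\phi_3^2
+e^{i\lambda\phi}\,\frac i\lambda\cL\omega~. $$
If $E=O(s;\mu)$, the new coefficient $i\lambda^{-1}\cL\omega$ is
$O(s/L;\mu)$. Apply this $P$ times for each phase, starting from
$E^\phi$, and take real parts. We obtain $\xi=O(r^2/\lambda;\lambda)$ and
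$b=O(r^2;\lambda)$ with
$$ \cL\xi+{\rm Re}\sum_\phi e^{i\lambda\phi}E^\phi
=b\,d\phi_3^2+O(r^2L^{-P};\lambda)~. $$
To leading order only the phases $\phi_2+\phi_1$ and $\phi_2-\phi_1$
contribute to $b$. For them $X=(-1/3,1)$ and $X=(-1,1)$ respectively, so
$$ |b|\leq\Big(\frac29+2\Big)a_1a_2+Cr^2/L\leq5r^2~. $$
Since $\Delta_3\geq9r^2$, the function $c=(\Delta_3-Q_3(a)-b)^{1/2}$ is
at least $r$, and $c=O(r;\lambda)$. By (\ref{expand}) and
(\ref{amplitude}), the map $\hat u=u+Y$ satisfies
$$ \hat u^*e=u^*e+\Delta-c^2d\phi_3^2+O(r^2L^{-P};\lambda)~. $$
Moreover $\dr^2\hat u=O(r\lambda;\lambda)$ and
$G_0/4\leq\hat u^*e\leq4G_0$.

We can therefore use (\ref{expand}) again, for $\hat u$, with frequency
$\hat\lambda=L^P\lambda$ and
$$ \hat w=\frac{\sqrt2\,c}{\hat\lambda}\sin\hat\lambda\phi_3~,\qquad
\hat\xi=-\frac{c^2}{4\hat\lambda}\sin(2\hat\lambda\phi_3)\,d\phi_3~. $$
The terms containing $dc$ or the second fundamental form of $\hat u$ are
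$O(r^2L^{-P};\hat\lambda)$. The others add up to
$$ c^2\big(2\cos^2\hat\lambda\phi_3-\cos2\hat\lambda\phi_3\big)d\phi_3^2
=c^2d\phi_3^2~. $$
The resulting map $v$ satisfies all the stated estimates. Each of the two
iterations used at most $P$ derivatives, and the remaining operations at
most five. $\Box$

\medskip

{\bf Proof of Proposition \ref{chart}:} Since $\alpha_0<1/3$, we can fix
$P\geq3$ with $(P-1)/(2\alpha_0)\geq\frac32(P-1)+3$. Set
$$ \Lambda=L^{P-1},\qquad\kappa=L^{-1/2},\qquad
\delta_q=\tfrac12L^{-2P}\Lambda^{-q}, $$
$$ \mu_q=\mu_0\Lambda^{q/(2\alpha_0)},\qquad\tau_q=T\delta_q^{-1/p}~. $$
Then $\mu_{q+1}\geq\Lambda^{1/2}L^{P+2}\mu_q$. The large constants
$L,T,\mu_0$ are chosen in this order, and $L$ depends only on $P$ and
$k$.

Below, $C$ depends only on $P$ and $k$. Constants $C_*$ may also depend
on $L$ and on the data, but not on $q,T,\mu_0$. We write $o(s_q)$ for a
quantity whose ratio to $s_q$ tends to $0$ as $\mu_0\to\infty$, uniformly
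in $q$. Thus
\begin{equation}\label{small}
\mu_q^{-\alpha_0}=o(\delta_q^{1/2})~,\qquad\mu_q^{-1}=o(\delta_q^{3/2})~.
\end{equation}
As $\Lambda$ is fixed before $\mu_0$, the symbols $o(\delta_q)$ and
$o(\delta_{q+2})$ have the same meaning.

\smallskip
{\em Cut-off functions.} Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$ \chi_q=\chi\Big(\frac{\rho-\delta_q}{\delta_{q+1}}\Big)~,\qquad
\gamma_q=\gamma+(\rho-\delta_q)\chi_qG~,\qquad
\rho_q=\rho-\delta_{q+1}-(\rho-\delta_q)\chi_q~. $$
Then $\gamma_0=\gamma$, and $\gamma_q\to\gamma+\rho G$ uniformly. At step
$q$ we work with
$$ \tau=\tau_q~,\qquad W=\{\rho>\delta_{q+1}+\delta_{q+2}/2\}~,\qquad
r=\rho_q^{1/2}\ \mbox{ on }W~. $$
On $W$ we have $\delta_{q+2}/2\leq r^2\leq2\delta_q\leq L^{-2P}$, and
$r^2\geq\delta_q/4$ wherever $\rho\geq\delta_q/2$.

Where $\rho>2\delta_q$, the functions $\rho_q$ and $\chi_{q+1}$ are
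constant. Elsewhere the derivatives of $\rho=\psi^p$ of order $j\geq1$ in
$(t,x)$ are bounded by $C_*\delta_q^{1-j/p}$. So those of
$\rho_q/\delta_{q+2}$ and of $\chi_{q+1}$ are everywhere bounded by
$C_*\delta_q^{-j/p}$. If $T$ is large, it follows that, for all $q$,
\begin{equation}\label{cut1}
|du|_\tau\leq|du|+1~,\qquad|\chi_{q+1}|_\tau\leq2~,\qquad
|\rho_qG|_\tau\leq Cr^2\ \mbox{ on }W~.
\end{equation}
Since $\gamma_q+\rho_qG=\gamma+(\rho-\delta_{q+1})G$, we also have
\begin{equation}\label{cut2}
|\dr\chi_{q+1}|_\tau\leq C_*\delta_q^{-1/2}~,\qquad
|\dr^j(\rho_qG)|_\tau+|\dr^j\gamma_q|_\tau\leq C_*\delta_q^{1-j}
\end{equation}
for $1\leq j\leq2P+5$.

\smallskip
{\em The induction.} Starting from $u_0=u$, we construct $C^k$ paths
$u_q$ in $C^1(U,\R^3)$ such that:
\begin{enumerate}
\item[(a)] the support of $u_q-u$ is contained in $\{\rho>\delta_q\}$;
\item[(b)] $|u_q^*e-\gamma_q|_{\tau_q}\leq\kappa\delta_q$;
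\item[(c)] $|du_q(t,x)-du_q(t,y)|_{\tau_q}\leq\kappa\delta_q^{1/2}$
whenever $|x-y|\leq1/\mu_q$;
\item[(d)] $|u_q-u_{q-1}|_{\tau_q}\leq C/\mu_{q-1}$ and
$|du_q-du_{q-1}|_{\tau_q}\leq C\delta_{q-1}^{1/2}$, if $q\geq1$.
\end{enumerate}
For $q=0$, (c) follows from (\ref{small}) and the rest is clear. Suppose
that $u_0,\dots,u_q$ have been found. For $L$ large, (d) and (\ref{cut1})
give $|du_q|_\tau\leq|du|+2$, which is bounded by an absolute constant.

Fix $(t,x)\in W$ and let $r=r(t,x)$. On the disc of radius $1/\mu_q$
about $x$,
\begin{equation}\label{disc}
|u_q^*e-\gamma_q|_\tau\leq4\kappa r^2~,\qquad
|du_q-du_q(t,x)|_\tau\leq2\kappa r~.
\end{equation}
If $\rho(t,x)\geq\delta_q/2$, this follows from (b) and (c). Otherwise,
by (\ref{small}), the disc lies in $\{\rho<\delta_q\}$. There $u_q=u$ and
$\gamma_q=\gamma$, and the oscillation of $du$ is at most
$C_*\mu_q^{-\alpha_0}=o(\delta_{q+2}^{1/2})$.

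Denote by a bar the convolution in $x$ with a non-negative mollifier
supported in the disc of radius $1/\mu_q$. Put $\bar u=\overline{u_q}$
and $\Delta=\gamma+(\rho-\delta_{q+1})G-\bar u^*e$, so that
$$ \Delta=\rho_qG+(\gamma_q-\overline{\gamma_q})
+\overline{(\gamma_q-u_q^*e)}+\big(\overline{u_q^*e}-\bar u^*e\big)~. $$
The last term equals $\overline{Z^TZ}-\bar Z^T\bar Z$, where
$Z(t,y)=du_q(t,y)-du_q(t,x)$ with $x$ frozen. By (\ref{disc}), the last
two terms are $O(\kappa r^2;\mu_q)$. So is
$\gamma_q-\overline{\gamma_q}$, by (\ref{small}) and (\ref{cut2}), while
$\rho_qG=O(r^2;\mu_q)$ by (\ref{small})--(\ref{cut2}). Hence, for $L$
large,
$$ \Delta=O(r^2;\mu_q)~,\qquad|\Delta-r^2G_0|\leq2\sigma r^2~,\qquad
G_0/3\leq\bar u^*e\leq3G_0~. $$
From (\ref{disc}) we also get $\dr^2\bar u=O(r\mu_q;\mu_q)$ and
$|d\bar u-du_q|_\tau\leq Cr$.

Lemma \ref{stage} thus applies to $\bar u$ and $\Delta$, with $C_0$
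depending only on $P$ and $k$. It gives a map $v$ on $W$ such that
\begin{equation}\label{v1}
|v^*e-\gamma-(\rho-\delta_{q+1})G|_\tau\leq\frac CL\,\delta_{q+1}~,\qquad
|\dr^2v|_\tau\leq\frac CL\,\delta_{q+1}^{1/2}\mu_{q+1}~,
\end{equation}
\begin{equation}\label{v2}
|v-u_q|_\tau\leq C/\mu_q~,\qquad|dv-du_q|_\tau\leq Cr~.
\end{equation}
The support of $\chi_{q+1}$ lies in $W$, so we can define
$$ u_{q+1}=u_q+\chi_{q+1}(v-u_q)~. $$
By (\ref{small}), (\ref{cut2}) and (\ref{v2}),
$|(v-u_q)\,d\chi_{q+1}|_\tau=o(\delta_q)$. Properties (a) and (d) follow.

For (b) and (c), consider the open sets
$$ W_1=\{\rho>\delta_{q+1}+2\delta_{q+2}\}~,\qquad
W_2=\{\rho<\delta_{q+1}+3\delta_{q+2}\}~. $$
By (\ref{small}), each segment of length at most $1/\mu_{q+1}$ in
$\{t\}\times U$ lies in one of them. On $W_1$ we have $\chi_{q+1}=1$, so
(b) and (c) follow from (\ref{v1}) once $C/L\leq\kappa/2$.

On $W_2$ we have $u_q=u$, and on $W_2\cap W$ we have
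$r^2\leq3\delta_{q+2}\leq3\delta_{q+1}/L^2$. So
$|du_{q+1}-du|_\tau\leq C\delta_{q+1}^{1/2}/L$ on $W_2$. This gives (c),
because the oscillation of $du$ on the segment is
$o(\delta_{q+1}^{1/2})$. Finally, on $W_2$,
$$ u_{q+1}^*e=(1-\chi_{q+1})\gamma+\chi_{q+1}v^*e
-\chi_{q+1}(1-\chi_{q+1})(v-u)^*e+o(\delta_q)~, $$
the error being measured by $|\cdot|_\tau$. By (\ref{v1}), the first two
terms add up to $\gamma_{q+1}$ within $C\delta_{q+1}/L$. By (\ref{v2}),
the third is at most $C\delta_{q+1}/L^2$. This proves (b).

\smallskip
{\em The limit.} By (d), the $u_q$ converge in $C^k([0,1];C^1)$ to a map
$\tilde u$, and $\tilde u^*e=\gamma+\rho G$ by (b). Let $i\leq k$ and
$1/\mu_{q+1}\leq|x-y|\leq1/\mu_q$. Then (c) and (d) give, with constants
independent of $q$,
$$ |\dr_t^id\tilde u(t,x)-\dr_t^id\tilde u(t,y)|
\leq C'\delta_q^{1/2-k/p}\leq C''|x-y|^{\alpha_0(1-2k/p)}~. $$
This exponent exceeds $\alpha_1$. By interpolation, each
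$\dr_t^i\tilde u$ is continuous with values in $C^{1,\alpha_1}$, so
$\tilde u$ is a $C^k$ path in that space. By (a), $\tilde u=u$ where
$\rho=0$. By (d), $|d\tilde u-du|\leq CL^{-P}$ and
$|\tilde u-u|\leq C/\mu_0$, which gives the last two assertions. $\Box$

\section{Bendings below the exponent $1/3$}

We now assemble the local construction on a closed surface.

\begin{thm}\label{flexible}
Let $(\Sigma,I)$ be a closed smooth Riemannian surface, and let
$f_0,f_1:\Sigma\to\R^3$ be regularly homotopic smooth isometric
immersions. For every $\alpha\in(0,1/3)$ and every integer $k\geq1$, they
are joined by a $C^k$ path in $C^{1,\alpha}(\Sigma,\R^3)$ of isometric
immersions. If $f_0$ and $f_1$ are smoothly isotopic embeddings, the path
can be chosen to consist of embeddings.
\end{thm}

{\bf Proof:} Cover $\Sigma$ by the interiors of closed coordinate discs
$U_1,\dots,U_s$ in each of which $|I-G_0|\leq\sigma/2$. Choose exponents
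$1/3>\alpha_0>\dots>\alpha_s=\alpha$, and an integer $p$ admissible in
Proposition \ref{chart} for each consecutive pair. Let
$\delta\in(0,1/5]$ be smaller than the corresponding constants
$\delta_0$. Take smooth functions $\psi_i\geq0$, supported inside $U_i$,
with $\sum\psi_i^p=1$, and put $\rho(t)=\delta\,t^p(1-t)^p$.

We first make a smooth path which is almost isometric, following Nash and
Kuiper. Let $(F_t)$ be a smooth regular homotopy equal to $f_0$ for
$t\leq1/3$ and to $f_1$ for $t\geq2/3$. Choose $c\in(0,1)$ with
$cF_t^*e<I$ for all $t$. Let $\zeta:[0,1]\to[0,1]$ be smooth, equal to
$1$ on $[1/3,2/3]$ and to $0$ near $0$ and $1$. The immersions
$u=(1-(1-c)\zeta^2)^{1/2}F$ satisfy
$$ I-u^*e=\zeta^2(I-cF^*e)~. $$
Near any point of $[0,1]\times\Sigma$, the positive form $I-cF^*e$ is a
combination, with smooth positive coefficients, of three squares
$d\phi^2$, where the functions $\phi$ do not depend on $t$. By a
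partition of unity made of squares, $I-u^*e$ is thus a finite sum of
terms $a^2d\phi^2$, with $a$ smooth, supported over a chart, and zero
where $\zeta=0$.

Split each term into $l$ equal ones, so that $a=O(l^{-1/2})$. For each
term in turn, replace the current map $u$ by
$$ u+\frac{\sqrt2\,a}{\lambda}\sin(\lambda\phi)\,n
-\frac{a^2}{4\lambda}\sin(2\lambda\phi)\,du(\nabla\phi)~, $$
where the gradient is that of $u^*e$. The induced metric changes by
$$ a^2d\phi^2+\tfrac14a^4\cos^2(2\lambda\phi)\,|\nabla\phi|^2d\phi^2
+O(1/\lambda)~. $$
Take the successive values of $\lambda$ large enough. The metrics then
stay above half the initial one, so $|\nabla\phi|$ is bounded
independently of $l$, and the total error is $O(1/l)$. We obtain a smooth
family $\hat F$, equal to $F$ where $\zeta=0$, with $\hat F^*e$ as close
to $I$ as we wish.

Now let $u^0=(1-\rho)^{1/2}\hat F$. Its ends are $f_0$ and $f_1$, and its
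induced metric is $I-\rho G$, where
$$ G=I+\frac{1-\rho}{\rho}\,(I-\hat F^*e)~. $$
The last term vanishes for $t$ outside the support of $\zeta$, and $\rho$
has a positive minimum on that support. So $G$ is smooth, and for $l$
large $|G-G_0|\leq\sigma$ in every $U_i$.

Apply Proposition \ref{chart} in $U_1,\dots,U_s$ in turn, with the
functions $\rho\psi_i^p$. After $i$ steps we have a $C^k$ path $u^i$ in
$C^{1,\alpha_i}(\Sigma,\R^3)$ with induced metric
$$ I-\rho\sum_{j>i}\psi_j^p\,G~. $$
This metric is smooth and lies between $G_0/2$ and $2G_0$ in each disc,
so the next step is allowed. The ends do not move, since
$\rho(0)=\rho(1)=0$. The path $u^s$ is the required one.

For embeddings, start from an isotopy $F$. If $l$ is large, each
corrugation and each use of Proposition \ref{chart} replaces a family $u$
by a family $\tilde u$ with $|d\tilde u(X)-du(X)|\leq\frac12|du(X)|$. This
makes $\tilde u(t,\cdot)$ injective on all discs of some radius depending
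only on $u$. If $u$ consists of embeddings, the remaining pairs of points
stay apart once $\tilde u$ is close enough to $u$ in $C^0$, which we are
free to arrange. $\Box$

\begin{cor}\label{eversion}
The isometric embeddings $x\mapsto x$ and $x\mapsto-x$ of the unit sphere
in $\R^3$ are joined by a $C^1$ path in $C^{1,\alpha}$ of isometric
immersions if $\alpha<1/3$. They are not if $\alpha>1/3$.
\end{cor}

{\bf Proof:} Any two smooth immersions of $S^2$ in $\R^3$ are regularly
homotopic \cite{Sma59}, so Theorem \ref{flexible} gives the first
assertion. Both embeddings have oriented normal $n(x)=x$. Their total
mean curvatures are therefore $-8\pi$ and $8\pi$, and Corollary
\ref{bending} gives the second assertion. $\Box$

\medskip

Along such a path $S=0$ and $I'=0$. Hence, for $\alpha<1/3$, no
definition of the total mean curvature which agrees with the usual one on
smooth immersions can satisfy (\ref{schlafli}). Taking the product with a
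flat torus gives the same conclusion in every dimension, in the flat
manifold $\R^3\times T^{m-2}$.

The formula also fails for embedded surfaces. The next example is an
instance of the flipped surfaces discussed in \cite{RS00}.

\begin{ex}
Take a smooth closed convex surface containing a flat disc. Replace that
disc by the graph of $b(|x|)$, or by that of $-b(|x|)$, where $b\neq0$ is
a small, smooth, non-increasing function, constant near $0$ and zero near
the rim. The two surfaces are joined by a $C^1$ path of isometric
$C^{1,\alpha}$ embeddings if $\alpha<1/3$, and are not if $\alpha>1/3$.
\end{ex}

Indeed, they are isometric and isotopic. The two graphs contribute
$$ \pm2\pi\int\Big(\frac{db}{dr}-\arctan\frac{db}{dr}\Big)dr\neq0 $$
to the total mean curvature, so Theorem \ref{flexible} and Corollary
\ref{bending} apply.

The case $\alpha=1/3$ is not decided here. Note also that Corollary
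\ref{bending} concerns differentiable paths. It does not settle whether
individual isometric immersions remain flexible for some $\alpha>1/3$.

\begin{thebibliography}{BBVW23}

\bibitem[AR98]{AR98} F.~J. Almgren and I.~Rivin. The mean curvature
integral is invariant under bending. {\em Geom. Topol. Monogr.},
1:1--21, 1998.

\bibitem[BBVW23]{BBVW} M.~Bridgeman, K.~Bromberg, F.~Vargas Pallete and
Y.~Wang. Universal Liouville action as a renormalized volume and its
gradient flow. arXiv:2311.18767.

\bibitem[Ber03]{Ber03} A.~Bernig. Variation of curvatures of subanalytic
spaces and Schl\"afli-type formulas. {\em Ann. Global Anal. Geom.},
24:67--93, 2003.

\bibitem[Bon98]{Bon98} F.~Bonahon. A Schl\"afli-type formula for convex
cores of hyperbolic 3-manifolds. {\em J. Differential Geom.}, 50:25--58,
1998.

\bibitem[CDS12]{CDS12} S.~Conti, C.~De Lellis and L.~Sz\'ekelyhidi, Jr.
$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings. In
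{\em Nonlinear Partial Differential Equations}, Abel Symp.~7, Springer,
2012. arXiv:0905.0370.

\bibitem[CET94]{CET94} P.~Constantin, W.~E and E.~S. Titi. Onsager's
conjecture on the energy conservation for solutions of Euler's equation.
{\em Comm. Math. Phys.}, 165:207--209, 1994.

\bibitem[CHI25]{CHI25} W.~Cao, J.~Hirsch and D.~Inauen. A Nash--Kuiper
theorem for isometric immersions beyond Borisov's exponent.
arXiv:2503.13867.

\bibitem[CS19]{CS19} W.~Cao and L.~Sz\'ekelyhidi, Jr. Global Nash--Kuiper
theorem for compact manifolds. arXiv:1906.08608.

\bibitem[DP20]{DP20} C.~De Lellis and M.~R. Pakzad. The geometry of
$C^{1,\alpha}$ flat isometric immersions. arXiv:2001.11000.

\bibitem[Gro86]{Gro86} M.~Gromov. {\em Partial Differential Relations}.
Springer, 1986.

\bibitem[IL26]{IL26} D.~Inauen and M.~Lewicka. Flexibility for the
Monge--Amp\`ere system implies flexibility for isometric immersions into
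Riemannian manifolds. arXiv:2611.24712.

\bibitem[K\"al78]{Kal78} A.~K\"all\'en. Isometric embedding of a smooth
compact manifold with a metric of low regularity. {\em Ark. Mat.},
16:29--50, 1978.

\bibitem[Kui55]{Kui55} N.~H. Kuiper. On $C^1$-isometric imbeddings I, II.
{\em Proc. Kon. Acad. Wet. Amsterdam A}, 58:545--556, 683--689, 1955.

\bibitem[LPS21]{LPS21} S.~Li, M.~R. Pakzad and A.~Schikorra. Fractional
Sobolev isometric immersions of planar domains. arXiv:2103.01723.

\bibitem[Nas54]{Nas54} J.~Nash. $C^1$ isometric imbeddings. {\em Ann. of
Math.}, 60:383--396, 1954.

\bibitem[NN26]{NN26} I.~Newell and L.~Nguyen. Cartan's and Gauss's
equations and rigidity theorems for isometric embeddings in low Sobolev
regularity. arXiv:2607.02412.

\bibitem[RS99]{RS99} I.~Rivin and J.-M. Schlenker. The Schl\"afli formula
in Einstein manifolds with boundary. {\em Electron. Res. Announc. Amer.
Math. Soc.}, 5:18--23, 1999.

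\bibitem[RS00]{RS00} I.~Rivin and J.-M. Schlenker. On the Schl\"afli
differential formula. arXiv:math/0001176.

\bibitem[Sma59]{Sma59} S.~Smale. A classification of immersions of the
two-sphere. {\em Trans. Amer. Math. Soc.}, 90:281--290, 1959.

\bibitem[Sou04]{Sou04} R.~Souam. The Schl\"afli formula for polyhedra and
piecewise smooth hypersurfaces. {\em Differential Geom. Appl.},
20:31--45, 2004.

\end{thebibliography}

\end{document}
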